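\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{hypa}{Hypothesis A}
\numberwithin{equation}{section}

\newcommand{\lra}{\longrightarrow}
\newcommand{\co}{\colon}
\newcommand{\smin}{\smallsetminus}
\newcommand{\TOP}{\textup{TOP}}
\newcommand{\STOP}{\textup{STOP}}
\newcommand{\SOr}{\textup{SO}}
\newcommand{\Or}{\textup{O}}
\newcommand{\Spin}{\textup{Spin}}
\newcommand{\map}{\textup{map}}
\newcommand{\sign}{\textup{sign}}
\newcommand{\inte}{\textup{int}\,}
\newcommand{\ho}{\textup{h}}
\newcommand{\ta}{\textup{t}}
\DeclareMathOperator*{\holim}{holim}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\HQ}{\underline{H}\QQ}
\newcommand{\sE}{\mathscr E}
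\newcommand{\sK}{\mathscr K}
\newcommand{\sS}{\mathscr S}
\newcommand{\sW}{\mathscr W}

\begin{document}

\title{Rational Pontryagin classes and circle actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Pontryagin classes of a vector bundle of rank $n$ vanish in degrees above $2n$. For bundles with structure group $\STOP(n)$, where $n\ge5$, we show that they obey no rational constraint at all: the map $B\STOP(n)\to B\STOP$ has a rational section. This was known only after looping, and only for $n\ge6$. For $n=4$ we construct a bundle over $S^8$ with $p_2\ne0$. Consequently the relation $e^2=p_{n/2}$ holds in the rational cohomology of $B\STOP(n)$ only when $n=2$.
\end{abstract}

\maketitle

\section{Introduction}
Write $\TOP(n)$ for the homeomorphism group of $\RR^n$ and $\STOP(n)$ for its orientation preserving subgroup. Since $B\SOr\to B\STOP$ is a rational equivalence, the Pontryagin classes identify $B\STOP_\QQ$ with $\prod_{k\ge1}K(\QQ,4k)$. They pull back to every $B\STOP(n)$, and for even $n$ they can be compared there with the Euler class $e$. Reis and Weiss \cite{ReisWeiss} studied the following statement, whose analogue for vector bundles is classical.

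\begin{hypa}
For even $n>0$ one has $e^2=p_{n/2}$ in $H^{2n}(B\STOP(n);\QQ)$.
\end{hypa}

They proved it equivalent to a statement about smooth maps to the plane, and to a splitting statement in orthogonal calculus. They deduced that a failure for one $n$ would force failure for almost all $n$.

\smallskip
Weiss \cite{WeissDalian} then disproved the hypothesis for large $n$. Calculations in a range of degrees followed in \cite{KuRW,KrRW}. The two strongest results in all degrees both concern $n\ge6$. Galatius and Randal-Williams \cite{GRW} showed that the Pontryagin classes, together with $e$ if $n$ is even, are algebraically independent in $H^*(B\STOP(n);\QQ)$. Krannich and Kupers \cite{KKPont} showed that $B\STOP(n)\to B\STOP$ is onto on rational homotopy groups, or equivalently, that it has a rational section after looping. They point out that they do not obtain a section before looping, and that neither result implies the other.

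For $n=4,5$ the independence is proved in \cite{GRW} only in $H^*(-;\ZZ)\otimes\QQ$. This is a weaker statement, since these spaces are not known to have finite type. In particular it is left open in \cite[\S1.2]{GRW} whether $p_2-e^2$ can be nonzero on an $\RR^4$-bundle over a closed $8$-manifold.

\smallskip
We obtain the section before looping, lower the bound on $n$, and answer the last question.

\begin{thm}\label{thm-section}
For every $n\ge5$ the map $B\STOP(n)_\QQ\to B\STOP_\QQ$ has a section up to homotopy. Moreover
\[ B\STOP(5)_\QQ~\simeq~B\STOP_\QQ\times(\TOP/\TOP(5))_\QQ~. \]
\end{thm}

\begin{thm}\label{thm-four}
There is an oriented $\RR^4$-bundle over $S^8$ with $p_2\ne0$.
\end{thm}

\begin{cor}\label{cor-main}
For $n\ge5$ the classes $p_1,p_2,\dots$ are algebraically independent in $H^*(B\STOP(n);\QQ)$, and each is nonzero on some bundle over a sphere. The equation in hypothesis A holds for $n=2$ and fails for every even $n\ge4$.
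\end{cor}

There is no section for $n\le3$, where $\TOP(n)\simeq\Or(n)$. We do not decide whether there is one for $n=4$.

\medskip
To prove theorem~\ref{thm-section} we remove a thickened circle from $\RR^5$ and insert a mapping torus of the $E_8$ homology manifold. The result is $\RR^5$ again. We do this for all embedded circles at once, allowing them to rotate, and a signature calculation detects all the Pontryagin classes. The rotation has no fixed points on the circle. It follows that there are enough cycles of embedded circles, and even enough which are invariant under $\TOP(5)$ up to coherent homotopy. This invariance is what produces a section before looping.

The combination of signatures, manifold calculus and the Alexander trick is due to Weiss \cite{WeissDalian}, and is developed further in \cite{KKPont}. The use of finite group actions with conical singularities and unusual equivariant signatures is taken from \cite{GRW}. Our localization argument is modelled on Goodwillie's theorem that the periodic $S^1$-equivariant homology of a free loop space depends only on the fundamental group \cite{GoodLoop}. We do not use the results of \cite{WeissDalian,GRW,KKPont}.

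\smallskip
\emph{Organisation.} Section~\ref{sec-formal} reduces theorem~\ref{thm-section} to the existence of certain conjugation invariant homology classes. The invariant cycles of embedded circles are found in section~\ref{sec-calc} and converted into the required classes in section~\ref{sec-split}. Theorem~\ref{thm-four} is proved in section~\ref{sec-four}, by an independent argument. Section~\ref{sec-open} says what remains.

\section{Formal implications}\label{sec-formal}
Homology and cohomology are rational unless stated otherwise. Actions on spaces and spectra are understood in the coarse sense, so that an object with action of $G$ amounts to a fibered object over $BG$. Tangent bundles of topological manifolds are microbundles, which we identify with Euclidean bundles by the Kister--Mazur theorem. Vertical tangent bundles are denoted $T^v$.

We use the following facts from \cite{KirbySiebenmann}. The space $\TOP(5)/\Or(5)$ is $2$-connected. The Hirzebruch classes $L_k$ are defined on $B\STOP$, and the signature theorem holds for closed topological manifolds. Recall that $L_k$ is a nonzero multiple of $p_k$ modulo decomposables.

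Let a group $G$ act on a space $X$. We call a class in $H_m(X)$ \emph{invariant} if it lies in the image of $\pi_m\big((\HQ\wedge X_+)^{\ho G}\big)$. The same word is used for reduced homology. For $c\in H^{m+1}(BG)$ let $\Omega c\in H^m(G)$ be the looped class.

\begin{lem}\label{lem-central}
Let $G$ be a connected topological group and $Y=BG_\QQ$. Let $c\in H^{m+1}(BG)$, where $m>0$. Suppose that $\Omega c$ is nonzero on a class $z\in\tilde H_m(G)$ which is invariant for the conjugation action. Then $c$ is nonzero on the image of the evaluation map
\[ \pi_{m+1}(\map(Y,Y),\textup{id})\lra\pi_{m+1}Y. \]
\end{lem}

\proof Replace $G$ by the Kan loop group $\Gamma$ of a $1$-reduced model of $BG$. Then $\Omega c$ is represented by a homomorphism $h$ from $\Gamma$ to a simplicial $\QQ$-vector space of type $K(\QQ,m)$. Let $\hat\Gamma$ be the degreewise Malcev completion. The map $B\Gamma\to B\hat\Gamma$ is a rationalization \cite[IV.4, V.3]{BousfieldKan}; no finiteness assumption is needed.

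The logarithm identifies $\hat\Gamma$ with its Lie algebra $\mathfrak g$, a simplicial $\QQ$-vector space on which $\Gamma$ acts linearly by conjugation. The extension of $h$ to $\hat\Gamma$ is linear on $\mathfrak g$. The map $\Gamma\to\hat\Gamma\cong\mathfrak g$ extends to an equivariant linear map
\[ \rho\co\tilde\QQ[\Gamma]\lra\mathfrak g\cong\hat\Gamma, \]
and $h\rho$ is the linear extension of $h$. The source of $\rho$ is a model for $\Omega^\infty(\HQ\wedge\Gamma)$. Hence $z$ gives an element of $\pi_m(\hat\Gamma^{\ho\Gamma})$ whose image in $\pi_m\hat\Gamma$ is detected by $h$. Finally $\hat\Gamma^{\ho\Gamma}$ is the loop space of $\map(B\Gamma,B\hat\Gamma)\simeq\map(Y,Y)$ at the identity. \qed

\medskip
From now on $G$ is the universal (double) cover of $\STOP(5)$, so that $BG_\QQ\simeq B\STOP(5)_\QQ$. The next two sections prove the following.

\begin{prop}\label{prop-key}
For every $k\ge1$ the class $\Omega L_k$ is nonzero on a conjugation invariant element of $\tilde H_{4k-1}(G)$.
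\end{prop}

\proof[Proof of theorem~\ref{thm-section}, assuming proposition~\ref{prop-key}]
Lemma~\ref{lem-central} gives based maps $S^{4k}\to\map(Y,Y)$ whose evaluations are detected by $L_k$. The target is a monoid, so they extend to the James constructions $JS^{4k}\simeq_\QQ K(\QQ,4k)$. Composing self-maps of $Y$, we get
\[ J=\textup{colim}_k\,(JS^4\times\dots\times JS^{4k})\lra\map(Y,Y). \]
The composition $J\to Y\to B\STOP_\QQ$ is an isomorphism on rational homotopy groups. This gives a section for $n=5$, and stabilization gives one for all $n\ge5$. If $F$ is the homotopy fiber of $Y\to B\STOP_\QQ$, then the action map $J\times F\to Y$ is also an isomorphism on rational homotopy groups. \qed

\proof[Proof of corollary~\ref{cor-main}]
A map with a section is injective on cohomology and surjective on homotopy groups. This proves the first statement. Together with theorem~\ref{thm-four} it gives, for every even $n\ge4$, a bundle over $S^{2n}$ with $p_{n/2}\ne0$. For such a bundle $e^2=0$. For $n=2$ use $\STOP(2)\simeq\SOr(2)$. \qed

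\section{Manifold calculus and smoothing theory}\label{sec-calc}
For a smooth spin $5$-manifold $V$ without boundary, let $\sE(V)$ be the space of \emph{topological} embeddings $V\to\RR^5$ equipped with an identification of the induced spin structure with the given one. The group $G$ acts on it by composition.

Let $C\subset S^1$ be a finite subgroup acting on $\RR^4$ through a homomorphism to $\Spin(4)$, and put
\[ R=S^1\times_C\RR^4,\qquad B=\sE(R)_{\ho S^1}. \]
Here $S^1$ acts on $R$ by spin automorphisms. The space $B$ has an action of $G$ and carries a principal circle bundle $\tilde B\to B$, with Euler class $x$.

\begin{prop}\label{prop-cycles}
The space $B$ is connected. For every $j\ge0$ there is a $G$-invariant class $b_j\in H_{2j}(B)$ with $\langle x^j,b_j\rangle=1$.
\end{prop}

We apply manifold calculus to the functor $F(V)=\HQ\wedge\sE(V)_+$. It has Taylor approximations $F\to T_rF$, where $T_0F=F(\emptyset)=\HQ$. For $r>0$ the homotopy fiber of $T_rF(V)\to T_{r-1}F(V)$ is the spectrum of sections, trivial near the fat diagonal, of a fibered spectrum on the space of unordered configurations of $r$ points in $V$ \cite[\S\S8--9]{WeissEmb}. These constructions are natural in $F$ and continuous in $V$. See \cite{BoavidaWeiss,Turchin}, and \cite{KKOperad} for a treatment with tangential structures. In particular $G\times S^1$ acts on the tower for $V=R$.

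\begin{lem}\label{lem-conv}
The space $\sE(R)$ is connected, and $F(R)\to T_rF(R)$ is $(r+1)$-connected for $r\ge1$.
\end{lem}

\proof This is the argument of \cite{WeissHom}, adapted to topological embeddings. For open $U\subset S^1/C$ let $R_U$ be the part of $R$ over $U$. The functor $U\mapsto T_rF(R_U)$ is polynomial of degree $\le r$, and it agrees with $U\mapsto F(R_U)$ on unions of at most $r$ intervals. So it is the $r$-th approximation of the latter, and we may work on the circle.

Let $Q_0$ be a compact codimension zero submanifold of the circle. Let $Q_1,\dots,Q_j$, where $j\ge1$, be pairwise disjoint handles attached to it, of indices $q_i\in\{0,1\}$. The interiors of the sets $Q_0\cup\bigcup_{i\in I}Q_i$ form a $j$-cube. Say that a functor has property $(*)$ if it takes every such cube to a $\sum_i(2-q_i)$-cartesian cube. This implies that it is $2$-analytic with excess $0$. By \cite[Thm.~2.3]{GoodwillieWeiss} its $r$-th approximation on the circle is then $(r+1)$-connected. We establish $(*)$ in three steps.

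First let $\sE^{\textup{sm}}$ be the variant of $\sE$ with smooth embeddings. For $j\ge2$, the cubes of smooth embeddings in a $5$-manifold are $(-2+\sum_i(3-q_i))$-cartesian \cite{GoodwillieKlein}, which is enough. The spin data do not affect this, since they are added by a homotopy pullback along a map of section spaces, and section spaces give cartesian cubes. For $j=1$, a homotopy fiber is a space of spin embeddings of one handle in a simply connected $5$-manifold. If $q_1=0$, it is equivalent to the spin frame bundle and so is simply connected. If $q_1=1$, it is connected by general position. So $U\mapsto\sE^{\textup{sm}}(R_U)$ has property $(*)$.

Next, smoothing theory (\cite{Lashof}; see also \cite[\S5.6]{KKOperad}) provides a natural homotopy fiber sequence
\[ \sE^{\textup{sm}}(R_U)\lra\sE(R_U)\lra\Gamma(U), \]
where $\Gamma(U)$ is the section space of a bundle on $U$ with fiber $\TOP(5)/\Or(5)$. This fiber is $2$-connected. Hence $\Gamma$ has connected values and has property $(*)$. Therefore $U\mapsto\sE(R_U)$ has property $(*)$. The case $j=1$ shows that $\sE(R)$ is connected.

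Finally, faces of our cubes are cubes of the same kind, and the estimate in $(*)$ is additive. By the dual Blakers--Massey theorem \cite[Thm.~2.6]{GoodCalc}, the cubes of spaces $\sE(R_U)$ are $(j-1+\sum_i(2-q_i))$-cocartesian. The same then holds for the cubes of spectra $F(R_U)$. For $j$-cubes of spectra this is equivalent to $(*)$. \qed

\proof[Proof of proposition~\ref{prop-cycles}]
For an $\HQ$-module $X$ with action of $S^1$ there is a natural cofiber sequence
\[ \Sigma X_{\ho S^1}\lra X^{\ho S^1}\lra X^{\ta S^1}\overset{\partial}{\lra}\Sigma^2X_{\ho S^1} \]
defining the Tate construction \cite[I.4]{NikolausScholze}. If $X$ is coinduced from a finite subgroup, then $X^{\ta S^1}$ is a Tate construction for that subgroup, and it vanishes because we work rationally.

Multiplication in $S^1/C$ gives an equivariant map from the $r$-th symmetric power of $R$ to a circle on which $S^1$ acts with finite isotropy. So this symmetric power, together with its fat diagonal, is induced from a finite subgroup. Hence the $r$-th layer of the tower is coinduced from that subgroup. It follows that
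\[ T_rF(R)^{\ta S^1}\lra\HQ^{\ta S^1} \]
is an equivalence for every $r$. Homotopy orbits preserve connectivity. With lemma~\ref{lem-conv} we therefore obtain maps of spectra with action of $G$,
\[ \HQ^{\ta S^1}\overset{\simeq}{\longleftarrow}\holim_r T_rF(R)^{\ta S^1}\overset{\partial}{\lra}
\holim_r\Sigma^2T_rF(R)_{\ho S^1}\overset{\simeq}{\longleftarrow}\Sigma^2\HQ\wedge B_+~. \]
The action on the left-hand term is trivial, so its homotopy groups map to invariant classes in $H_*(B)$. The further composition to $\Sigma^2\HQ\wedge BS^1_+$ is the map $\partial$ for $X=\HQ$. That map is onto on homotopy groups, because $\HQ^{\ho S^1}$ has no homotopy in positive degrees. \qed

\section{Splitting classes}\label{sec-split}
The Milnor fiber $\{z\in\CC^3\mid z_1^2+z_2^3+z_3^5=\varepsilon,\ |z|\le1\}$ is homotopy equivalent to a wedge of eight $2$-spheres. Its intersection form is $-E_8$ and its boundary is the Poincar\'e homology sphere. The group $\mu_2\times\mu_3\times\mu_5$ acts on it. The representation on $H_2(-;\CC)$ is the sum of the characters which are nontrivial on each factor \cite[\S9]{Milnor}.

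Let $M$ be obtained by coning off the boundary. By the double suspension theorem of Cannon and Edwards \cite{Cannon}, the product of $M$ with any manifold of positive dimension is a topological manifold.

Let $C=\mu_{12}$, and let $g\in C$ act on $M$ by $(g^6z_1,g^4z_2,z_3)$. Its eigenvalues on $H_2(M;\CC)$ are $g^2$ and $g^{-2}$, each four times. Thus
\begin{equation}\label{eqn-signM}
\sign(g,M)=-4(g^2+g^{-2}).
\end{equation}
The fixed point $(0,0,\varepsilon^{1/5})$ has a linear neighborhood $\RR^4$ with weights $(6,4)$. This representation lifts to $\Spin(4)$, and we use it to define $R$ and $B$. Put
\[ R_0=S^1\times_CD^4,\qquad P=S^1\times_C(M\smin\inte D^4). \]
These are compact topological $5$-manifolds with circle actions and the same boundary.

\begin{lem}\label{lem-replace}
Given an embedding $R\to\RR^5$, let $K$ be the complement of $\inte R_0$ in $S^5=\RR^5\cup\infty$. Then $K\simeq S^3$, and there is a homeomorphism $K\cup P\to S^5$ which is the identity near $\infty$.
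\end{lem}

\proof The space $K$ is simply connected by van Kampen's theorem, and has the integral homology of $S^3$ by Alexander duality. The manifold $P$ is the mapping torus of a generator $h$ of $C$, acting on a space homotopy equivalent to a wedge of $2$-spheres. The eigenvalues of $h$ are primitive sixth roots of unity, so $\det(1-h)=1$. Therefore $P\to S^1/C$ is an isomorphism on $\pi_1$ and on integral homology, just as $R_0\to S^1/C$ is.

It follows that $K\cup P$ is a homotopy sphere, hence homeomorphic to $S^5$. By the Schoenflies theorem the complement of a small round ball about $\infty$ is a disk. The identity of that ball extends by coning. \qed

\medskip
We carry this out in families. Over a CW model of $B_{\ho G}$ we have an $\RR^5$-bundle $\xi$, pulled back from $BG$. We also have a bundle with fiber $R$ and structure group $S^1$, embedded fiberwise in $\xi$. Replacing $R_0$ by $P$ in each fiber gives a new bundle $\xi'$, which is locally trivial by isotopy extension. The group of compactly supported homeomorphisms of $\RR^5$ is weakly contractible by the Alexander trick. So lemma~\ref{lem-replace} and induction over cells give a bundle isomorphism
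\[ \psi\co\xi'\lra\xi \]
which is the identity near infinity.

Identify $T^v\xi$ with the pullback of $\xi$ to its own total space. The derivative of $\psi$ then becomes an automorphism of the pullback of $\xi$ to the bundle of exteriors $K\smin\infty$. It is the identity near $\infty$ and so extends over $K$. Such an automorphism is a fiberwise based map from the bundle of exteriors to the adjoint bundle of $\xi$, with fiber $\STOP(5)$. It lifts uniquely to $G$, as $K$ is simply connected.

Now take fibers over $BG$, and write $\sK\to B$ for the bundle of exteriors over $B$. We have constructed a $G$-map
\[ \varphi\co\sK/(B\times\infty)\lra G, \]
where $G$ acts on itself by conjugation. The source is the Thom space of an oriented spherical fibration. Let $\iota\in H^3(\sK,B\times\infty)$ be the Thom class, and define $\lambda_k\in H^{4k-4}(B)$ by
\[ \varphi^*(\Omega L_k)=\lambda_k\,\iota. \]

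\begin{prop}\label{prop-lambda}
For every $k\ge1$, the class $\lambda_k$ is a nonzero multiple of $x^{2k-2}$.
\end{prop}

\proof[Proof of proposition~\ref{prop-key}, assuming proposition~\ref{prop-lambda}]
The oriented spherical fibration is defined over $B_{\ho G}$. So the Thom equivalence
\[ \HQ\wedge\big(\sK/(B\times\infty)\big)\simeq\Sigma^3\HQ\wedge B_+ \]
respects the action of $G$. Apply its inverse to the class $b_{2k-2}$ of proposition~\ref{prop-cycles}, and then apply $\varphi$. The result is an invariant class on which $\Omega L_k$ takes the value $\langle\lambda_k,b_{2k-2}\rangle\ne0$. \qed

\medskip
The action of $G$ plays no part in the rest of this section. Over $B$ the bundle $\xi$ is trivial. Glue two copies of $B\times D^6$ along $\sK$, which embeds in $B\times S^5$ by the inclusion and by $\psi$. This gives a bundle $\pi\co\sW\to B$ of compact oriented $6$-manifolds homotopy equivalent to $S^4$. Its fiberwise boundary is made up of $R_0$ and $P$, so
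\[ \partial\sW=\tilde B\times_CM. \]
Let $w\in H^4(\sW)$ be the Mayer--Vietoris coboundary of $\iota$. Then $w^2=0$, and $H^*(\sW)$ is free over $H^*(B)$ on $1$ and $w$. By Poincar\'e duality in the fibers and the Leray--Hirsch theorem, $H^*(\sW,\partial\sW)$ is free on $v$ and $vw$, for a class $v$ of degree $2$. We normalize it so that $\pi_!(vw)=1$.

The class $x$ is nonzero by proposition~\ref{prop-cycles}. It vanishes on $\tilde B/C$ and hence on $\partial\sW$. Since $H^2(\sW,\partial\sW)$ is spanned by $v$, it follows that
\begin{equation}\label{eqn-v}
\text{the image of $v$ in $H^2(\sW)$ is a nonzero multiple of $x$.}
\end{equation}

Let $\tau$ be the stable vertical tangent bundle of $\sW$. It is trivial on the two halves, and its clutching function is the stabilization of $\varphi$. (The stable framing of $\partial D^6$ is homotopic over $\RR^5$ to the standard framing. Such a homotopy has no effect on the clutching function near $\infty$, where $\psi$ is the identity.) Therefore
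\begin{equation}\label{eqn-Ltau}
L_k(\tau)=\pm\lambda_kw.
\end{equation}

Let $\mu$ be the stable bundle on $M_{\ho C}$ determined by the tangent bundle of $M\times\RR$. The manifold $(S^1\times_CM)\times\RR$ is a flat bundle over the framed circle $S^1/C$. This identifies $\tau|_{\partial\sW}$ with the pullback of $\mu$. So $\tau$ extends to a stable bundle $\hat\tau$ on the homotopy pushout
\[ \hat\sW=\sW\cup_{\partial\sW}M_{\ho C}~. \]
We have $H^i(M_{\ho C})=0$ for $i>4$. For $k\ge2$ we may therefore regard $L_k(\hat\tau)$ as an element of $H^{4k}(\sW,\partial\sW)$, and put $\kappa_k=\pi_!L_k(\hat\tau)\in H^{4k-6}(B)$.

\begin{lem}\label{lem-kappa}
For $k\ge2$, the class $\kappa_k$ is, up to sign, the term in $x^{2k-3}$ of the Laurent series $8\cosh(8x)/\sinh(12x)$.
\end{lem}

\proof Rational homology is spanned by closed stably framed smooth manifolds. So it suffices to evaluate on such a manifold $B'\to B$, of dimension $4k-6$. Primes will denote pullbacks to $B'$.

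The manifold $\tilde B'/C$ is stably framed by the framings of $B'$ and of the circle. The framed bordism groups of $BC$ are finite in positive degrees. After replacing $B'$ by several copies, we can therefore write $\tilde B'=\partial Z$, where $Z$ is a free $C$-manifold and the framing extends over $Z/C$. Form the closed topological $4k$-manifold
\[ X=\sW'\cup(Z\times_CM). \]
The framings of $B'$ and $Z/C$ identify its stable tangent bundle with the pullback of $\hat\tau$ along the evident map $X\to\hat\sW$. The signature theorem gives
\[ \langle\kappa_k,[B']\rangle=\sign(X). \]

The piece $\sW'$ has signature zero. Indeed $H^{2k}(\sW',\partial\sW')$ is the direct sum of $H^{2k-2}(B')v$ and $H^{2k-6}(B')vw$. The first summand is isotropic because $H^{4k-4}(B')=0$, and the second because $w^2=0$. Novikov additivity and the K\"unneth formula now give
\begin{equation}\label{eqn-signX}
\pm\,\sign(X)=\frac1{12}\sum_{g\in C}\sign(g,M)\,\sign(g,Z),
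\end{equation}
with a sign that depends only on orientation conventions.

Close up $Z$ by attaching the disk bundle of $\tilde B'\to B'$, and call the result $\hat Z$. The group $C$ acts trivially on the homology of the disk bundle, so $\sign(g,\hat Z)-\sign(g,Z)$ is independent of $g$. Since $\sum_g\sign(g,M)=0$ by~(\ref{eqn-signM}), we may replace $Z$ by $\hat Z$ in~(\ref{eqn-signX}).

Put $q=e^{2x}$. For $g\ne1$ the fixed set in $\hat Z$ is $B'$, and the equivariant signature theorem \cite[\S6]{AtiyahSinger} reads
\[ \sign(g,\hat Z)=\Big\langle\frac{gq+1}{gq-1}\,,[B']\Big\rangle. \]
The same formula holds for $g=1$ if the pole is ignored. For $T\hat Z$ is stably the complex line bundle dual to $B'$, so that $\sign(\hat Z)=\langle(x\coth x-1)/x,[B']\rangle$. It remains to insert~(\ref{eqn-signM}) and use the identity
\[ \frac1{12}\sum_{g\in C}(g^2+g^{-2})\,\frac{gq+1}{gq-1}
=2\,\frac{q^{-2}+q^{-10}}{1-q^{-12}}=2\,\frac{\cosh 8x}{\sinh 12x}~, \]
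which follows by expanding in powers of $q^{-1}$. \qed

\proof[Proof of proposition~\ref{prop-lambda}]
The boundary of a fiber of $\sW$ contains a copy of $M$, and
\[ \langle L_1(\tau),[M]\rangle=\langle L_1(\mu),[M]\rangle=\sign(M\times\CC P^2)=-8. \]
So $\lambda_1\ne0$ by~(\ref{eqn-Ltau}). For $k\ge2$ write $L_k(\hat\tau)=av+\kappa_kvw$ with $a\in H^*(B)$. Map this to $H^*(\sW)$ and compare coefficients of $w$. By~(\ref{eqn-v}) and~(\ref{eqn-Ltau}), the class $\lambda_k$ is a nonzero multiple of $x\kappa_k$. In terms of Bernoulli polynomials,
\[ \frac{\cosh 8x}{\sinh 12x}=\frac{e^{20x}+e^{4x}}{e^{24x}-1}
=2\sum_{j\ge0}B_{2j}(\tfrac16)\,\frac{(24x)^{2j-1}}{(2j)!}~. \]
None of the numbers $B_{2j}(\frac16)=\frac12(1-2^{1-2j})(1-3^{1-2j})B_{2j}$ is zero. Now apply lemma~\ref{lem-kappa}. \qed

\section{Rank four}\label{sec-four}
We need three facts from \cite{Freedman} and \cite[8.7]{FreedmanQuinn}. Every integral homology $3$-sphere bounds a compact contractible topological manifold. Every homotopy $4$-sphere is homeomorphic to $S^4$. The space $\TOP(4)/\Or(4)$ is $2$-connected and has finite $\pi_3$.

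A \emph{reduction} of a stable oriented bundle is a lift of its classifying map to $B\STOP(4)$. Thus it is a section of a fibration with simply connected fiber $\TOP/\TOP(4)$. A bundle of rank four gives a \emph{tautological} reduction of its own stabilization.

Write $S^4=D_-\cup(S^3\times I)\cup D_+$, and fix a stable framing which is a product framing on $S^3\times I$. If an $8$-manifold submerses to $S^4$, its vertical tangent bundle then gives a reduction of its tangent bundle. We call this the \emph{vertical} reduction.

We would like to fill a bundle of homology $3$-spheres with contractible manifolds. The following substitute is enough.

\begin{prop}\label{prop-fill}
Let $E\to S^4$ be a smooth bundle whose fiber $\Sigma$ is an integral homology $3$-sphere, and let $\Delta$ be a compact contractible manifold with boundary $\Sigma$. There exist
\begin{itemize}
\item[(i)] a compact topological $8$-manifold $N$ with boundary $E$;
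\item[(ii)] a homotopy equivalence $N\to S^4$ which extends the projection, and which is a trivial bundle with fiber $\Delta$ over $\inte D_-$;
\item[(iii)] a reduction $\xi$ of $TN$ which is vertical over $\inte D_-$ and on a collar of $E$.
\end{itemize}
\end{prop}

\proof Trivialize $E$ over $D_-\cup(S^3\times I)$ and over $D_+$, so that the trivializations agree at one point of $\partial D_+$. Attach $D_-\times\Delta$ and $D_+\times\Delta$ to $E\times[0,2]$ along $E\times0$. Then delete $S^3\times(0,1)\times\Sigma\times[0,1)$. The result is a compact manifold $Q$ with two boundary components, $E\times2$ and $\sS$. It has a vertical reduction, as one sees by enlarging $D_\pm$ slightly. We have to fill in $\sS$.

Put $\Delta_1=\Delta\cup(\Sigma\times[0,1])$ and $V=I\times\Delta_1$. Let $A$ be the contractible manifold $\partial V\smin(1\times\inte\Delta)$. Then
\[ \sS=(S^3\times A)\cup(\partial D_+\times\Delta) \]
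is a bundle over $S^3$ with fiber $\partial V$.

Let $r_0$ be the tautological reduction of $T\partial V$. Let $r_1$ be the reduction of $T\partial V$ obtained from the reduction $T\Delta_1$ of $TV$. Here we use a collar which is the product collar near $1\times\Delta$, so that $r_1=r_0$ there. Using the same collar and the framing of $S^3$, the vertical reduction of $Q$ restricts to a reduction $r$ of $T^v\sS$. It is given by $r_1$ on $S^3\times A$ and is tautological elsewhere.

Choose a small disk $D\subset\inte A$. The space $A\smin\inte D$ is simply connected, and its integral homology relative to $\partial A$ vanishes. By obstruction theory, $r_1$ is homotopic relative to $1\times\Delta$ to a reduction $r_2$ which equals $r_0$ outside $D$. Hence $r$ is homotopic to the reduction which is given by $r_2$ on $S^3\times D$ and is tautological elsewhere.

Now $\partial V$ is a homotopy $4$-sphere, so the complement of a disk slightly larger than $D$ is again a disk. The Alexander trick gives a fiberwise homeomorphism
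\[ \chi\co\sS\lra S^3\times\partial V \]
which is the identity near $S^3\times D$. Fiberwise homeomorphisms preserve tautological reductions. Therefore $\chi$ carries $r$, up to homotopy, to the pullback of $r_2$, and hence to the pullback of $r_1$. But $r_1$ extends over $V$. So the vertical reduction of $Q$ extends over
\[ N=Q\cup_\chi(S^3\times V). \]
Extend the projection by any map $S^3\times V\to S^3\times I$ over $S^3$ with the given boundary values. The resulting map $N\to S^4$ is a homotopy equivalence on the three pieces corresponding to $D_-$, $S^3\times I$ and $D_+$, and on their intersections. So it is a homotopy equivalence. \qed

\medskip
To calculate with $\xi$ we use the usual formula for signature defects. We include the proof because $N$ is only a topological manifold.

Let a finite group $\Pi$ act orthogonally on $D^{4j}$, freely on the boundary. For $g\in\Pi$ let $\theta_1(g),\dots,\theta_{2j}(g)$ be rotation angles compatible with the orientation. Let $X=X_0\cup D^{4j}$ be a closed oriented manifold, and let $N$ be a compact connected oriented topological manifold with boundary $S^{4j-1}/\Pi$. Suppose that $f\co X_0\to N$ extends the covering map of the boundaries and has positive degree. Gluing $f^*TN$ to $TD^{4j}$ gives a bundle $\tau_f$ on $X$.

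\begin{lem}\label{lem-defect}
In this situation
\[ |\Pi|\,\sign(N)=\langle L_j(\tau_f),[X]\rangle+(-1)^j\sum_{g\ne1}\prod_{i=1}^{2j}\cot\frac{\theta_i(g)}2~. \]
\end{lem}

\proof Let $\upsilon$ be the flat vector bundle on $B\Pi$ given by the representation. Together with $TN$ it defines a bundle $\hat\tau$ on the homotopy pushout $\hat N=N\cup_{\partial N}B\Pi$. This space has a rational fundamental class. The map $f$ extends to a map $X\to\hat N$ of degree $|\Pi|$, under which $\hat\tau$ pulls back to $\tau_f$.

Consider smooth manifolds over $B\Pi$ whose stable tangent bundle is identified with the pullback of $\upsilon$. Their bordism groups are finite in positive degrees. So for some $m>0$ we can close up $m$ copies of $N$ with such a manifold $Z$, and then
\[ m\,\sign(N)+\sign(Z)=m\,\langle L_j(\hat\tau),[\hat N]\rangle. \]
Close up the $\Pi$-cover of $-Z$ with $m$ copies of $D^{4j}$ to obtain $\hat Z$. Then $-|\Pi|\,\sign(Z)=\sum_g\sign(g,\hat Z)$. The term for $g=1$ is zero, because $\hat Z$ is stably parallelizable. By \cite[\S6]{AtiyahSinger} the other terms are $m(-1)^j\prod_i\cot(\theta_i(g)/2)$. \qed

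\begin{prop}\label{prop-HP}
There is an oriented $\RR^4$-bundle on $\HH P^2$ with
\[ e=\pm120\,u,\qquad p_1=724\,u,\qquad p_2=\tfrac{469440}{7}\,u^2, \]
where $u$ generates $H^4(\HH P^2;\ZZ)$. In particular $p_2\ne e^2$.
\end{prop}

\proof Let $X=\HH P^2=X_0\cup D^8$, where $D^8\subset\HH^2$ is the unit disk and $X_0$ is a disk bundle over $\HH P^1=S^4$. Choose $u$ so that $p_1(X)=2u$. Then $L(X)=1+\frac23u+u^2$.

Let $\Pi\subset S^3$ be the binary icosahedral group, acting on $\HH^2$ by right multiplication. Then $E=S^7/\Pi\to S^4$ is a bundle of Poincar\'e spheres. Take $N$ and $\xi$ from proposition~\ref{prop-fill}. Let $\Lambda\subset X$ be the projective line through $0\in\HH^2$ and the center of $D_-$. Since $\Delta$ is contractible and $N\simeq S^4$, the covering $S^7\to E$ extends to a map $f\co X_0\to N$ which takes $\Lambda\cap X_0$ to the fiber $\Delta$. This is a rational homology equivalence of pairs of degree $120$, so $\sign(N)=1$.

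On $S^7$ both $f^*\xi$ and $T^vX_0$ are equal to $T^vS^7\oplus\RR$. Use the trivialization of $T^vS^7$ given by the action of $S^3$ to extend them over $D^8$. This gives bundles $\xi'$ and $\gamma$ on $X$. The stable isomorphisms $f^*TN\cong f^*\xi$ and $TX_0\cong T^vX_0$ agree on $S^7$. Hence we have an equality of stable bundles
\[ \delta:=\xi'-\gamma=\tau_f-TX. \]
Since $\Delta$ has Euler characteristic $1$, evaluation on $\Lambda$ gives $e(\xi')=\pm120u$ and $e(\gamma)=\pm u$. The vector bundle $\gamma$ has $p_1=2u$ and $p_2=e^2=u^2$, so that
\[ L(\gamma)=1+\tfrac23u+\tfrac1{15}u^2. \]

Orient $\Lambda$ by right multiplication with $i$. Then $\langle u,[\Lambda]\rangle=1$. Indeed, right multiplication by $S^1$ extends to $X$ and has two fixed points on $\Lambda$. At $0$ the tangent and normal bundles of $\Lambda$ both have weights $(1,1)$, and at infinity the action on the normal bundle is trivial. The localization formula gives $\langle p_1(X),[\Lambda]\rangle=2$.

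An element of $\Pi$ with real part $\cos\theta$ has all rotation angles equal to $\theta$, both on $D^8$ and on $\Lambda\cap D^8$. Put $t=\cot^2(\theta/2)$. The elements other than $1$ are as follows.
\[
\begin{array}{c|cccccc}
\theta & \pi & \pi/2 & \pi/3 & 2\pi/3 & \pi/5,\ 3\pi/5 & 2\pi/5,\ 4\pi/5\\ \hline
\text{number} & 1 & 30 & 20 & 20 & 12\text{ each} & 12\text{ each}\\
t & 0 & 1 & 3 & 1/3 & 5\pm2\sqrt5 & 1\pm2/\sqrt5
\end{array}
\]
Hence $\sum t=722/3$ and $\sum t^2=60094/45$.

Write $L(\delta)=1+au+bu^2$. Apply lemma~\ref{lem-defect} first to $\Lambda\cap X_0\to\Delta$, noting that $\xi|_\Delta=T\Delta$ and that $T\Lambda$ is stably trivial. Then apply it to $f$. We find
\[ 0=a-\sum t,\qquad 120=(1+\tfrac23a+b)+\sum t^2. \]
From $L(\xi')=L(\gamma)L(\delta)$ it follows that
\[ L_1(\xi')=\tfrac{724}3\,u,\qquad
L_2(\xi')=\big(\tfrac1{15}+119-\tfrac{60094}{45}\big)u^2=-\tfrac{54736}{45}\,u^2. \]
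Since $L_1=p_1/3$ and $L_2=(7p_2-p_1^2)/45$, the bundle $\xi'$ has the stated classes. \qed

\proof[Proof of theorem~\ref{thm-four}]
Let $\alpha\co\HH P^2\to B\STOP(4)_\QQ$ classify the bundle of proposition~\ref{prop-HP}. As $\pi_3(\TOP(4)/\Or(4))$ is finite, the restriction of $\alpha$ to $S^4$ lifts to $B\SOr(4)_\QQ\simeq K(\QQ^2,4)$. The lift extends over $\HH P^2$. This gives a second map $\beta\co\HH P^2\to B\STOP(4)_\QQ$, which agrees with $\alpha$ on $S^4$ and satisfies $\beta^*(p_2-e^2)=0$.

The difference of $\alpha$ and $\beta$ on the top cell is an element of $\pi_8B\STOP(4)\otimes\QQ$ on which $p_2-e^2$ is nonzero. Since $e^2$ vanishes on spheres, a multiple of this element is the required bundle. \qed

\section{Optimistic option}\label{sec-open}
One would like theorem~\ref{thm-section} to give a section for $n=4$ as well, the only rank still in question. Vector bundles and theorem~\ref{thm-four} show that $B\STOP(4)\to B\STOP$ is onto on rational homotopy groups in degrees below $12$. We do not know whether $p_3$ is nonzero in $H^{12}(B\STOP(4);\QQ)$.

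The construction of section~\ref{sec-split} needs a tube whose cross-section has an intersection form, and so begins in rank five. The proof of proposition~\ref{prop-fill} uses a base which is a union of two disks, since only two contractible fillings can be glued to a sphere at a time. A version of that proposition over $\HH P^2$ would be the next step.

\end{document}
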